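\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{theoremE}{Theorem E}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal O}
\newcommand{\ba}{\mathfrak a}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sT}{\mathcal T}
\newcommand{\bH}{\mathbb H}
\newcommand{\bZ}{\mathbb Z}
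\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Uniform vanishing and global division]{Uniform vanishing, global division and the effective Nullstellensatz in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a substitute for Nadel vanishing that holds on every projective scheme over a field. It says that the cohomology of $\ba^{k+c}$ maps to zero in the cohomology of $\ba^k$ after a controlled twist, where $c$ does not depend on the ideal $\ba$. We deduce a geometric effective Nullstellensatz on arbitrary projective varieties in every characteristic. On a smooth variety satisfying Kodaira vanishing, the bounds are exactly those found by Ein and Lazarsfeld over the complex numbers. We also show that sections vanishing deeply enough along an ideal belong to the subspace $P^0$ of Schwede and Tucker, and that Grothendieck's theorem on formal functions holds with a single constant for all ideals.
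\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective variety of dimension $n$, and let $s_1,\dots,s_r$ be sections of a line bundle $L$ which cut out an ideal sheaf $\ba$. A division theorem gives conditions under which a section $s$ of another line bundle can be written globally as $\sum h_js_j$. For smooth complex varieties, Ein and Lazarsfeld \cite{EL} proved such a theorem for sections of adjoint bundles lying in a multiplier ideal of $\ba$. From it they derived their geometric effective Nullstellensatz. Their argument applies Kawamata--Viehweg vanishing on a log resolution of $\ba$, and that vanishing theorem is false in characteristic $p>0$.

Schwede and Tucker \cite{ST} found a version of the division theorem in characteristic $p$. It concerns a subspace $P^0$ of the sections lying in the test ideal $\tau(X,\ba^m)$, defined by means of Frobenius traces. They point out a drawback: they had no way to recognize that a section belongs to $P^0$ from its order of vanishing along $\ba$, and so they could not deduce the Nullstellensatz.

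We remove this obstacle. The principle is that, after a bounded loss in the exponent of $\ba$, one only needs vanishing theorems for twists of a fixed sheaf on $X$ itself. On a smooth variety it takes the following form. Line bundles are written additively throughout, and $\bs^\alpha=s_1^{\alpha_1}\cdots s_r^{\alpha_r}$.

\begin{theoremA}[Division of all sections, Section \ref{sec.smooth}]
Let $X$ be a smooth, or just normal and Gorenstein, projective variety over an algebraically closed field. Let $s_1,\dots,s_r\in H^0(X,L)$ generate a reduction of a nonzero ideal $\ba$, and let $M$ be a line bundle with
\[
H^j\big(X,M+(r-1-j)L\big)=0\qquad(1\le j\le r-1).
\]
For $m\ge r$, every section of $M+mL$ lying in the multiplier ideal of $\ba^m$ can be written as
\[
\sum_{|\alpha|=m-r+1}h_\alpha\bs^\alpha,\qquad h_\alpha\in H^0\big(X,M+(r-1)L\big).
\]
In characteristic $p$ this applies, in particular, to every section lying in $\tau(X,\ba^m)$.
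\end{theoremA}

If $X$ is smooth, $L$ is nef and $M-K_X$ is ample, the hypothesis is an instance of Kodaira vanishing on $X$. It therefore holds when $X$ is Frobenius split \cite{MR}, or lifts to $W_2$ with $p\ge n$ \cite{DI}. It cannot be omitted; see Proposition \ref{prop.necessary}.

Our main result makes no assumption on the singularities of $X$. In fact $X$ need not be reduced.

\begin{theoremB}[Uniform vanishing and division, Section \ref{sec.general}]
Let $X$ be a projective scheme of dimension $n$ over a field, and let $\sF$ be a coherent sheaf. There are an integer $c$ and an ample line bundle $H$, depending only on $X$ and $\sF$, with the following property. Let $\ba$ be the ideal generated by any sections $s_1,\dots,s_r$ of any nef line bundle $L$. Let $k\ge1$, and let $N$ be a line bundle such that $N-H-(k+n)L$ is nef. Then:
\begin{itemize}
\item[(a)] the map $H^i\big(X,\ba^{k+c}\sF(N)\big)\to H^i\big(X,\ba^k\sF(N)\big)$ is zero for all $i>0$;
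\item[(b)] $H^0\big(X,\ba^{k+c}\sF(N)\big)\subseteq\sum_{|\alpha|=k}\bs^\alpha\cdot H^0\big(X,\sF(N-kL)\big)$.
\end{itemize}
\end{theoremB}

The shift by $c$ is unavoidable, even on $\bP^3$ (Remark \ref{rem.shift}). For test ideals, Theorem B gives a form of Nadel vanishing, together with the criterion for membership in $P^0$ that was missing in \cite{ST}.

\begin{theoremC}[Test ideals, Section \ref{sec.test}]
Let $X$ be a normal projective variety of dimension $n$ over an algebraically closed field of characteristic $p>0$, and let $\Delta\ge0$ be a $\bQ$-divisor with $K_X+\Delta$ $\bQ$-Cartier. There are an integer $c$ and an ample line bundle $H$, depending only on $(X,\Delta)$, with the following property. Suppose that $L$ is nef, that $\ba\ne0$ is an ideal with $\ba(L)$ globally generated, that $t\ge0$ is real, and that $N-H-(t+n+1)L$ is nef. Then the map
\[
H^i\big(X,N\otimes\tau(X,\Delta,\ba^{t+c})\big)\longrightarrow H^i\big(X,N\otimes\tau(X,\Delta,\ba^{t})\big)
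\]
is zero for $i>0$. For $i=0$ its image lies in $P^0\big(X,N\otimes\tau(X,\Delta,\ba^t)\big)$.
\end{theoremC}

To state the Nullstellensatz, let $\pi:Y\to X$ be the normalized blowup of $\ba\neq0$ and write $\ba\O_Y=\O_Y(-\sum r_iE_i)$. The images $Z_i=\pi(E_i)$ are the \emph{distinguished subvarieties} of $\ba$. A section vanishing to order $e$ at the generic point of $Z_i$ has $\ord_{E_i}\ge e$. When $L$ is ample, the B\'ezout inequality $\sum r_i\deg_LZ_i\le(L^n)$ bounds the $r_i$.

\begin{theoremD}[Geometric effective Nullstellensatz, Section \ref{sec.null}]
Let $X$ be a projective variety of dimension $n$ over an algebraically closed field of any characteristic. Let $L$ be ample, let $s_1,\dots,s_r\in H^0(X,L)$ be not all zero, and let $s\in H^0(X,N)$. Then $s=\sum h_js_j$ with $h_j\in H^0(X,N-L)$ in each of the following cases.
\begin{itemize}
\item[(a)] $X$ is smooth or pseudo-rational, $H^j(X,N-(j+1)L)=0$ for $1\le j\le n$, and $\ord_{E_i}(s)\ge(n+1)r_i$ for all $i$.
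\item[(b)] $X$ is arbitrary, $N-H-(n+1)L$ is nef, and $\ord_{E_i}(s)\ge\mu r_i$ for all $i$. Here the integer $\mu$ and the line bundle $H$ depend only on $X$.
\end{itemize}
\end{theoremD}

For a smooth complex variety and $N=K_X+(n+1)L+A$ with $A$ ample, part (a) is the theorem of \cite{EL}. For polynomials, effective forms of the Nullstellensatz in all characteristics are due to Koll\'ar \cite{Ko} and Jelonek \cite{Je}, and Hickel \cite{Hi} proved a Brian\c con--Skoda version on affine space. Andersson and Wulcan \cite{AW} treated singular complex varieties using residue currents. Part (b) and Corollary \ref{cor.affine} give statements of their type in every characteristic.

The method also gives a result with no positivity hypothesis. For a fixed ideal $I$, it is the theorem on formal functions \cite[4.1]{EGA}.

\begin{theoremE}[Uniform formal functions, Section \ref{sec.formal}]
Let $R$ be of finite type over a field or over $\bZ$, let $X$ be proper over $R$, and let $\sF$ be coherent on $X$. There is an integer $c$ such that, for every ideal $I\subseteq R$, every $k\ge1$ and every $i$:
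\begin{itemize}
\item[(a)] the kernel of $H^i(X,\sF)\to H^i(X,\sF/I^{k+c}\sF)$ lies in $I^kH^i(X,\sF)$;
\item[(b)] $H^i(X,\sF/I^{k+c}\sF)$ and $H^i(X,\sF)$ have the same image in $H^i(X,\sF/I^k\sF)$.
\end{itemize}
\end{theoremE}

The closest earlier work on the method is local. Uniform Artin--Rees and Brian\c con--Skoda theorems originate with Huneke \cite{Hu}; see \cite{AHS} for syzygies. Ma, McDonald, R.G.\ and Schwede \cite{MMRS} proved the Brian\c con--Skoda theorem for pseudo-rational rings by finding an exact subcomplex of the Buchsbaum--Eisenbud complex on a blowup, and they used alterations to obtain uniform bounds. Both ideas are used here, and Lemma \ref{lem.invertible}(b) is their construction with a line bundle carried along. To pass to global cohomology we need to control the higher homology of these complexes, with coefficients in any coherent sheaf and independently of the number of generators. This is done in Theorem \ref{thm.uniform}.

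Our statements fall short of the characteristic zero theory in two respects. In Theorem A we do not show that the coefficients lie in the next multiplier ideal. In Theorems B and C we require $L$ to be nef, and we do not compute $c$.

\section{The main ideas for mild singularities}\label{sec.smooth}

We first introduce the complexes used in the paper and prove Theorem A, for which no alterations are needed.

\begin{convention}
All schemes are separated and of finite type over a field or over $\bZ$. A variety is an integral scheme over an algebraically closed field. We write $\sF(N)=\sF\otimes N$, and $D(X)$ for the derived category of quasi-coherent sheaves.
\end{convention}

Let $S=\bZ[x_1,\dots,x_r]$. For $k\ge1$, the module $S/(x_1,\dots,x_r)^k$ has a graded free resolution \cite{BE}
\[
Q_k:\quad 0\to S(-k-r+1)^{b_r}\to\cdots\to S(-k-1)^{b_2}\to S(-k)^{b_1}\to S\to0 .
\]
We place $S$ in cohomological degree $0$. The last map is given by the monomials of degree $k$, and the other differentials have linear entries. Fix graded chain maps $\varphi:Q_{k+1}\to Q_k$ which are the identity on $S$. In negative degrees the entries of $\varphi$ are also linear.

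Let $\bs=(s_1,\dots,s_r)$ be sections of a line bundle $L$ on a scheme $X$, generating an ideal $\ba$. Replacing $S(-e)$ by $\O_X(-eL)$ and $x_j$ by $s_j$ gives complexes $Q_k(\bs)$ of vector bundles, with maps $\varphi(\bs)$ between them. Their formation commutes with pullback. Deleting the term $\O_X$ and shifting gives a complex $C_k(\bs)$ with
\[
C_k(\bs)^{-j}=\O_X\big(-(k+j)L\big)^{b_{j+1}}\qquad(0\le j\le r-1).
\]
It has an augmentation $\varepsilon(\bs):C_k(\bs)\to\O_X$ with image $\ba^k$.

\begin{lemma}\label{lem.invertible}
Suppose that $\ba=\O_X(-G)$ for an effective Cartier divisor $G$, possibly zero.
\begin{itemize}
\item[(a)] The map $\sH^{-j}(Q_{k+1}(\bs))\to\sH^{-j}(Q_k(\bs))$ is zero for all $j,k\ge1$. The same is true if $\ba=0$.
\item[(b)] For $m=k+r-1$, the inclusion $\O_X(-mG)\to\O_X$ factors in $D(X)$ through $\varepsilon(\bs)$.
\end{itemize}
\end{lemma}

\begin{proof}
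Let $g$ be the canonical section of $\O_X(G)$. Then $s_j=gt_j$, where the $t_j$ are sections of $L-G$ with no common zero. After inverting any $x_j$, the complex $Q_k$ is a bounded exact complex of free modules, hence is split exact. It follows that $Q_k(\bt)$ is exact.

(a) If $\ba=0$, then $\varphi(\bs)$ vanishes in negative degrees. Otherwise work locally and trivialize $L$ and $\O_X(G)$, so that the complexes for $\bs$ and $\bt$ have the same terms. Let $z$ be a cycle of $Q_{k+1}(\bs)$ in degree $-j$. Each differential $d(\bs)$ is a power of the nonzerodivisor $g$ times $d(\bt)$, so $z$ is also a cycle of $Q_{k+1}(\bt)$. By exactness, $\varphi(\bt)z=d(\bt)w$ for some $w$ in degree $-j-1$. Both matrices in this equation have linear entries, because $j\ge1$. Multiplying by $g$ gives $\varphi(\bs)z=d(\bs)w$.

(b) The complex $C'=C_k(\bt)(-mG)$ is a resolution of $\O_X(-mG)$. Its term in degree $-j$ is $C_k(\bs)^{-j}\big(-(r-1-j)G\big)$. Map this term to $C_k(\bs)^{-j}$ by $g^{r-1-j}$. Since $d(\bs)=g\,d(\bt)$ on these complexes, we obtain a chain map $C'\to C_k(\bs)$. Finally $\varepsilon(\bs)g^{r-1}=g^m\varepsilon(\bt)$, so it lifts the inclusion.
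\end{proof}

The terms of $C_k(\bs)$ do not depend on $\ba$. This is the source of all our vanishing statements.

\begin{lemma}\label{lem.hyper}
Let $\sF$ be coherent, let $N$ be a line bundle, and consider
\[
\varepsilon^i:\bH^i\big(X,C_k(\bs)\otimes\sF(N)\big)\to H^i\big(X,\ba^k\sF(N)\big).
\]
\begin{itemize}
\item[(a)] If $H^{i+j}\big(X,\sF(N-(k+j)L)\big)=0$ for $0\le j\le r-1$, the source of $\varepsilon^i$ is zero.
\item[(b)] If $H^{j}\big(X,\sF(N-(k+j)L)\big)=0$ for $1\le j\le r-1$, the image of $\varepsilon^0$ is $\sum_{|\alpha|=k}\bs^\alpha H^0(X,\sF(N-kL))$.
\end{itemize}
\end{lemma}

\begin{proof}
Use the hypercohomology spectral sequence with
\[
E_1^{-j,q}=H^q\big(X,\sF(N-(k+j)L)\big)^{b_{j+1}}.
\]
In case (a), all terms of total degree $i$ vanish. In case (b), only $E_1^{0,0}$ can be nonzero in total degree $0$, so it surjects onto $\bH^0$.
\end{proof}

A normal Cohen--Macaulay integral scheme $X$ is \emph{pseudo-rational} if the trace $\pi_*\omega_Y\to\omega_X$ is an isomorphism for every proper birational $\pi:Y\to X$ with $Y$ normal. Regular schemes \cite[\S4]{LT} and $F$-rational varieties \cite{Sm} have this property. The next lemma is well known; compare \cite{Kov}.

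\begin{lemma}\label{lem.split}
If $X$ is pseudo-rational and $\pi$ is as above, then $\O_X\to R\pi_*\O_Y$ has a left inverse in $D(X)$.
\end{lemma}

\begin{proof}
The sheaf $\omega_Y$ is the lowest cohomology sheaf of $\pi^!\omega_X$. The composition
\[
\omega_X\cong\pi_*\omega_Y\to R\pi_*\omega_Y\to R\pi_*\pi^!\omega_X\to\omega_X
\]
is the identity. Its last arrow is the Grothendieck dual of $\O_X\to R\pi_*\O_Y$, so dualizing gives the result.
\end{proof}

\begin{theorem}\label{thm.sharp}
Let $X$ be a normal Cohen--Macaulay variety, and suppose $\ba\ne0$. Let $\pi:Y\to X$ be the normalized blowup of $\ba$, with $\ba\O_Y=\O_Y(-G)$. Let $k\ge1$ and $m=k+r-1$. Consider one of the following pairs of sheaves $\sF_m\subseteq\sF$:
\begin{itemize}
\item[(i)] $\sF=\omega_X$ and $\sF_m=\pi_*\omega_Y(-mG)$;
\item[(ii)] $\sF=\O_X$ and $\sF_m=\overline{\ba^m}=\pi_*\O_Y(-mG)$, where $X$ is pseudo-rational.
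\end{itemize}
Then $\sF_m\subseteq\ba^k\sF$, and this inclusion factors in $D(X)$ through $C_k(\bs)\otimes\sF\to\ba^k\sF$.
\end{theorem}

\begin{proof}
Put $\sG=\omega_Y$ in case (i) and $\sG=\O_Y$ in case (ii). There is a map $\theta:R\pi_*\sG\to\sF$ which restricts to the natural inclusion on $\pi_*\sG$. It is the trace in case (i), and is given by Lemma \ref{lem.split} in case (ii).

On $Y$, Lemma \ref{lem.invertible}(b) gives a map $\O_Y(-mG)\to\pi^*C_k(\bs)$. Take its derived tensor product with $\sG$, push forward, and use the projection formula. We obtain
\[
\sF_m\to R\pi_*\sG(-mG)\to C_k(\bs)\otimes R\pi_*\sG\xrightarrow{1\otimes\theta}C_k(\bs)\otimes\sF\to\ba^k\sF .
\]
The composition is a morphism between sheaves. Followed by $\ba^k\sF\subseteq\sF$, it is the inclusion of $\sF_m$. This proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem A]
An ideal and a reduction of it have the same normalized blowup and the same divisor $G$. Define an ideal $J_m$ by $J_m\otimes\omega_X=\pi_*\omega_Y(-mG)$. In any characteristic, the multiplier ideal of $\ba^m$ is the intersection of the analogous ideals over all normal birational models on which $\ba$ becomes invertible, so it lies in $J_m$. In characteristic $p$ it contains $\tau(X,\ba^m)$, by the intersection formula following \cite[Theorem A]{ST}.

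Now apply Theorem \ref{thm.sharp}(i) and Lemma \ref{lem.hyper}(b) with $k=m-r+1$ and $N=M+mL-K_X$. Here $\omega_X(N-(k+j)L)$ is the line bundle $M+(r-1-j)L$, so the required vanishing is our hypothesis.
\end{proof}

\section{Uniformity via alterations}

On a singular scheme Lemma \ref{lem.split} fails. We show that Lemma \ref{lem.invertible}(a) nevertheless holds for all ideals and all coherent sheaves, once $\varphi$ is replaced by a bounded iterate.

\begin{definition}
An inverse system $(A_k)_{k\ge1}$ of groups or sheaves is \emph{$c$-null} if $A_{k+c}\to A_k$ is zero for every $k$. A family of inverse systems is \emph{uniformly null} if all its members are $c$-null for a single $c$.
\end{definition}

Subsystems and quotients of $c$-null systems are $c$-null. An extension of a $c$-null system by a $c'$-null system is $(c+c')$-null. We use these facts without further comment.

A \emph{datum} on $X$ consists of an open subset $U$, a line bundle $L$ on $U$, and a finite sequence $\bs$ of sections of $L$, of any length. For a coherent sheaf $\sF$ on $X$, put
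\[
\sT_{i,k}(\bs;\sF)=\sH^{-i}\big(Q_k(\bs)\otimes\sF|_U\big).
\]
As $k$ varies these form an inverse system $\sT_i(\bs;\sF)$, and $\sT_{0,k}(\bs;\sF)=\sF/\ba^k\sF$ on $U$. A short exact sequence of sheaves gives a long exact sequence of inverse systems.

\begin{theorem}\label{thm.uniform}
Fix a scheme $X$, a coherent sheaf $\sF$ and an integer $i\ge1$. As $\bs$ ranges over all data on $X$, the systems $\sT_i(\bs;\sF)$ are uniformly null.
\end{theorem}

For a single datum this is a familiar consequence of the Artin--Rees lemma. The case $i=1$, applied to a quotient of sheaves, contains Huneke's uniform Artin--Rees theorem for these schemes. We need one lemma.

\begin{lemma}\label{lem.push}
Let $f:Y\to U$ be proper with $\dim Y\le d$, let $\bs$ be a sequence of sections of a line bundle on $U$, and let $i\ge1$. If $\sT_j(f^*\bs;\O_Y)$ is $c$-null for $i\le j\le i+d$, then the system $\sH^{-i}\big(Q_k(\bs)\otimes Rf_*\O_Y\big)$ is $(d+1)c$-null.
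\end{lemma}

\begin{proof}
By the projection formula, $Q_k(\bs)\otimes Rf_*\O_Y\cong Rf_*Q_k(f^*\bs)$. Hence the system in question has a filtration whose graded pieces are subquotients of $R^af_*\sT_{i+a}(f^*\bs;\O_Y)$ for $0\le a\le d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.uniform}]
Call a sheaf \emph{good} if the conclusion holds for every $i\ge1$, with a constant that may depend on $i$. Extensions and direct summands of good sheaves are good.

\emph{Step 1: if $X$ is regular and integral, then $\O_X$ is good.} Let $d=\dim X$ and take a datum, with ideal $\ba$ on $U$. If $\ba=0$, Lemma \ref{lem.invertible}(a) applies directly. Otherwise let $\pi:Y\to U$ be the normalized blowup of $\ba$. By Lemma \ref{lem.invertible}(a), the systems $\sT_j(\pi^*\bs;\O_Y)$ are $1$-null for all $j\ge1$. By Lemma \ref{lem.push}, the system $\sH^{-i}(Q_k(\bs)\otimes R\pi_*\O_Y)$ is $(d+1)$-null. It has $\sT_i(\bs;\O_X)$ as a direct summand, by Lemma \ref{lem.split}.

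\emph{Step 2: reduction to integral schemes.} Goodness can be checked on a finite open cover, so assume that $X$ is affine. We use Noetherian induction on the support. Every coherent sheaf has a finite filtration with quotients $\O_Z$, for integral closed subschemes $Z$ of its support. Restricting a datum from $X$ to $Z$ does not change $\sT_i(\bs;\O_Z)$. We may therefore assume that $X$ is integral and that all coherent torsion sheaves are good, and we must prove that $\O_X$ is good.

\emph{Step 3: descent from an alteration.} By \cite[Theorems 4.1 and 8.2]{dJ}, there is a proper, surjective and generically finite map $\rho:W\to X$ with $W$ regular and integral. Put $\sG=\rho_*\O_W$ and form the exact triangle
\[
\sG\to R\rho_*\O_W\to P\xrightarrow{+1}.
\]
The cohomology sheaves of $P$ are the $R^q\rho_*\O_W$ for $1\le q\le\dim W$. They are torsion, hence good. For $i\ge1$ we have exact sequences, compatible as $k$ varies,
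\[
\sH^{-i-1}\big(Q_k(\bs)\otimes P\big)\to\sT_{i,k}(\bs;\sG)\to\sH^{-i}\big(Q_k(\bs)\otimes R\rho_*\O_W\big).
\]
The systems on the right are uniformly null, by Step 1 for $W$ and Lemma \ref{lem.push}. Those on the left are filtered by subquotients of $\sT_{i+1+q}(\bs;R^q\rho_*\O_W)$ for $1\le q\le\dim W$, so they are uniformly null too. Thus $\sG$ is good.

Let $e\ge1$ be the rank of $\sG$. Since $X$ is affine and integral, there is an injection $\O_X^{e}\to\sG$ with torsion cokernel $\sG'$. The exact sequence
\[
\sT_{i+1}(\bs;\sG')\to\sT_i(\bs;\O_X)^{e}\to\sT_i(\bs;\sG)
\]
shows that $\O_X$ is good.
\end{proof}

\section{Vanishing and division on arbitrary schemes}\label{sec.general}

The following statement replaces Theorem \ref{thm.sharp}.

\begin{proposition}\label{prop.lift}
For every scheme $X$ and coherent sheaf $\sF$ there is an integer $c$ with the following property. For all line bundles $L$ and $N$, all sequences $\bs$ of sections of $L$, all $k\ge1$ and all $i\ge0$, the image of
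\[
H^i\big(X,\ba^{k+c}\sF(N)\big)\to H^i\big(X,\ba^k\sF(N)\big)
\]
lies in the image of the map $\varepsilon^i$ of Lemma \ref{lem.hyper}.
\end{proposition}

\begin{proof}
Let $d=\dim X$. By Theorem \ref{thm.uniform}, there is $c_0$ such that $\sT_j(\bs;\sF)$ is $c_0$-null for all data and all $1\le j\le d$. Let $K_k$ be the kernel of the surjection of complexes $C_k(\bs)\otimes\sF\to\ba^k\sF$. It lies in degrees $\le0$, and $\sH^{-j}(K_k)=\sT_{j+1,k}(\bs;\sF)$ for $j\ge0$. We have exact sequences, compatible as $k$ varies,
\[
\bH^i\big(X,C_k(\bs)\otimes\sF(N)\big)\xrightarrow{\varepsilon^i}H^i\big(X,\ba^k\sF(N)\big)\to\bH^{i+1}\big(X,K_k(N)\big).
\]
The last system is filtered by subquotients of $H^a\big(X,\sT_{a-i}(\bs;\sF)(N)\big)$ for $i+1\le a\le d$. It is therefore $dc_0$-null, and so is the system of cokernels of $\varepsilon^i$. Take $c=dc_0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
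Take $c$ from Proposition \ref{prop.lift}. Fujita's vanishing theorem \cite{Fu}, valid in every characteristic, provides an ample $H$ such that $H^q(X,\sF(B))=0$ whenever $q>0$ and $B-H$ is nef. For $0\le j\le n$, the line bundle
\[
N-(k+j)L-H=\big(N-H-(k+n)L\big)+(n-j)L
\]
is nef. For $j>n$, cohomology in degrees $\ge j$ vanishes for dimension reasons. So the hypothesis of Lemma \ref{lem.hyper}(a) holds for every $i>0$, and that of Lemma \ref{lem.hyper}(b) holds as well. Both assertions now follow from Proposition \ref{prop.lift}.
\end{proof}

\section{Formal functions}\label{sec.formal}

Here Theorem \ref{thm.uniform} is used twice, once on $X$ and once on $\Spec R$.

\begin{proof}[Proof of Theorem E]
Let $d=\dim X$ and $H^q=H^q(X,\sF)$. These are finite $R$-modules, and they vanish unless $0\le q\le d$. It suffices to treat one $i$ in this range. Choose generators $\bs$ of $I$, viewed as sections of the trivial bundle, and put
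\[
B_k=\bH^i\big(X,Q_k(\bs)\otimes\sF\big).
\]
Below, ``uniformly'' refers to all choices of $I$ and $\bs$.

The map $Q_k(\bs)\otimes\sF\to\sF/I^k\sF$ induces $\beta_k:B_k\to H^i(X,\sF/I^k\sF)$. Consider the spectral sequence with $E_2^{a,-j}=H^a(X,\sT_{j,k}(\bs;\sF))$. It shows that the kernel and cokernel of $\beta$ are filtered by subquotients of the terms with
\[
0\le a\le d,\qquad j\ge1,\qquad a-j\in\{i,i+1\}.
\]
This is a finite set of indices independent of $\bs$. By Theorem \ref{thm.uniform} on $X$, the kernel and cokernel of $\beta$ are uniformly null.

There is a second spectral sequence with the same abutment, in which
\[
E_1^{-j,q}=Q_k(\bs)^{-j}\otimes_RH^q,\qquad E_2^{-j,q}=\sT_{j,k}(\bs;H^q).
\]
It has an edge map $\alpha_k:H^i/I^kH^i=E_2^{0,i}\to B_k$. The kernel of $\alpha$ is filtered by subquotients of $E_2^{-j,i+j-1}$ for $2\le j\le d+1$. Its cokernel is filtered by subquotients of $E_2^{-j,i+j}$ for $1\le j\le d$. By Theorem \ref{thm.uniform} on $\Spec R$, both are uniformly null.

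The composition $\beta_k\alpha_k$ is the natural map $H^i/I^kH^i\to H^i(X,\sF/I^k\sF)$. Its kernel and cokernel are thus $c$-null for some $c$ independent of $I$. These are statements (a) and (b).
\end{proof}

\section{Test ideals and the subspaces \texorpdfstring{$P^0$}{P0}}\label{sec.test}

Let $(X,\Delta)$ be as in Theorem C, and write $\tau=\tau(X,\Delta)$. For every nonzero ideal $\ba$ and every integer $k\ge0$,
\begin{equation}\label{eq.sandwich}
\tau(X,\Delta,\ba^{k+n})\subseteq\ba^k\tau\subseteq\tau(X,\Delta,\ba^k).
\end{equation}
The second inclusion is a basic property of test ideals \cite{HY}. For the first, localize at a closed point and replace $\ba$ by a reduction with at most $n$ generators, which does not change its test ideals. Then apply Skoda's theorem: for such an ideal, $\tau(X,\Delta,\ba^t)=\ba\,\tau(X,\Delta,\ba^{t-1})$ when $t\ge n$ (see \cite[Theorem 4.1]{HT} and \cite[Lemma 3.26]{BSTZ}).

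Following \cite[\S8]{ST}, the subspace $P^0\big(X,N\otimes\tau(X,\Delta,\ba^t)\big)$ of $H^0\big(X,N\otimes\tau(X,\Delta,\ba^t)\big)$ is
\[
\bigcap_{\pi,D,e_0}\ \sum_{e\ge e_0}\Tr_{\pi\circ F^e}H^0\Big(Y,\O_Y\big(\big\lceil K_Y+p^e\pi^*(N-K_X-\Delta)-p^etG\big\rceil-D\big)\Big).
\]
Here $\pi:Y\to X$ ranges over the proper birational maps with $Y$ normal and $\ba\O_Y=\O_Y(-G)$ invertible, $D$ ranges over the effective divisors on $Y$, and $e_0\ge0$. We use two facts from \cite[\S\S3 and 8]{ST} about the case $\ba=\O_X$.
\begin{itemize}
\item The intersection is unchanged if only $\pi=\mathrm{id}_X$ is allowed.
\item Put $\mathcal L_{e,D}=\O_X(\lceil K_X-p^e(K_X+\Delta)\rceil-D)$. For all $D$ and $e_0$, the sheaf $\sum_{e\ge e_0}\Tr_{F^e}(F^e_*\mathcal L_{e,D})$ contains $\tau$.
\end{itemize}
Since $\Tr_{\pi\circ F^e}(u^{p^e}v)=u\Tr_{\pi\circ F^e}(v)$, the definition gives
\begin{equation}\label{eq.product}
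H^0\big(X,\ba^k(B')\big)\cdot P^0\big(X,\tau(B)\big)\subseteq P^0\big(X,(B+B')\otimes\tau(X,\Delta,\ba^t)\big)
\end{equation}
for all line bundles $B,B'$ and all integers $k\ge t$.

The next lemma uses a standard regularity argument; compare \cite{Sc}.

\begin{lemma}\label{lem.P0}
There is an ample $H_1$ such that $P^0(X,\tau(B))=H^0(X,\tau(B))$ whenever $B-H_1$ is nef.
\end{lemma}

\begin{proof}
Choose a very ample $A$, and a line bundle $B_0$ such that $B_0-K_X-\Delta-nA$ is ample. With $\pi=\mathrm{id}_X$, the subspaces defining $V=P^0(X,\tau(B_0))$ decrease as $D$ and $e_0$ grow. By finite dimensionality, one choice of $D$ computes $V$ for all large $e_0$.

Put $\mathcal E_e=(F^e_*\mathcal L_{e,D})(B_0)$. For $1\le i\le n$, the $\bQ$-divisor $\Gamma_i=B_0-K_X-\Delta-iA$ is ample, and
\[
H^i\big(X,\mathcal E_e(-iA)\big)=H^i\big(X,\O_X(\lceil K_X+p^e\Gamma_i\rceil-D)\big).
\]
Choose $l>0$ with $l\Gamma_i$ Cartier. Separating $p^e$ into residue classes modulo $l$ and applying Serre vanishing, we see that this group is zero for $e\gg0$. Hence $\mathcal E_e$ is $0$-regular, and so globally generated, for $e\gg0$. By the second fact above, $V$ generates $\tau(B_0)$.

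Let $\mathcal K$ be the kernel of $V\otimes\O_X\to\tau(B_0)$. By Fujita vanishing, there is an ample $H_1$ with $H^1(X,\mathcal K(B-B_0))=0$ whenever $B-H_1$ is nef. For such $B$ we get $H^0(X,\tau(B))=H^0(X,B-B_0)\cdot V$. This lies in $P^0(X,\tau(B))$ by \eqref{eq.product} for the unit ideal.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $c_0$ and $H_0$ be given by Theorem B for $\sF=\tau$. Put $c=c_0+n+1$ and $H=H_0+H_1$. Choose sections $\bs$ generating $\ba(L)$, and let $k=\lfloor t\rfloor+1$. Then $t<k\le t+1$, so $N-H-(k+n)L$ is nef. By \eqref{eq.sandwich},
\[
\tau(X,\Delta,\ba^{t+c})\subseteq\ba^{k+c_0}\tau\subseteq\ba^k\tau\subseteq\tau(X,\Delta,\ba^t).
\]
For $i>0$, the middle inclusion twisted by $N$ induces zero on $H^i$, by Theorem B(a). For $i=0$, Theorem B(b) and Lemma \ref{lem.P0} give
\[
H^0\big(X,\ba^{k+c_0}\tau(N)\big)\subseteq\sum_{|\alpha|=k}\bs^\alpha\cdot P^0\big(X,\tau(N-kL)\big).
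\]
Now apply \eqref{eq.product}.
\end{proof}

\section{The effective Nullstellensatz}\label{sec.null}

Keep the notation of Theorem D, and put $G=\sum r_iE_i$. Since $Y$ is normal, a section $s$ lies in $\overline{\ba^m}$ exactly when $\ord_{E_i}(s)\ge mr_i$ for every $i$.

The proof of the B\'ezout inequality in \cite{EL} works in any characteristic, and we recall it. The line bundles $\pi^*L$ and $P=\pi^*L-G$ are nef, and $P$ is $\pi$-ample. With $d_i=\dim Z_i$, we have
\begin{equation}\label{eq.bezout}
\begin{aligned}
(L^n)\ge(L^n)-(P^n)&=\sum_{j=0}^{n-1}\big(G\cdot\pi^*L^j\cdot P^{n-1-j}\big)\\
&\ge\sum_ir_i\big(E_i\cdot\pi^*L^{d_i}\cdot P^{n-1-d_i}\big)\ge\sum_ir_i\deg_LZ_i .
\end{aligned}
\end{equation}
The last step holds because $P$ has positive degree on the generic fiber of $E_i\to Z_i$.

\begin{proof}[Proof of Theorem D]
(a) The $s_j$ generate $P$ on the $n$-dimensional variety $Y$, so $n+1$ general linear combinations of them also do. Replacing $\bs$ by these combinations does not change $\overline{\ba^{n+1}}$, so we may assume $r=n+1$. Apply Theorem \ref{thm.sharp}(ii) and Lemma \ref{lem.hyper}(b) with $k=1$.

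(b) By Huneke's uniform Brian\c con--Skoda theorem \cite[Theorem 4.13]{Hu}, applied on a finite affine cover of the reduced scheme $X$, there is $c'$ with $\overline{\ba^{m+c'}}\subseteq\ba^m$ for all ideals $\ba$ and all $m\ge1$. Take $c$ and $H$ from Theorem B for $\sF=\O_X$, and put $\mu=1+c+c'$. Then $s$ lies in $\overline{\ba^\mu}\subseteq\ba^{1+c}$. Apply Theorem B(b) with $k=1$.
\end{proof}

In terms of polynomials we obtain the following. Over $\mathbb C$, see \cite{AW}.

\begin{corollary}\label{cor.affine}
Let $V\subseteq\mathbb A^{e}$ be a closed subvariety of dimension $n$ over an algebraically closed field, and let $\delta$ be the degree of its projective closure. There are integers $\mu$ and $b$, depending only on $V$, with the following property. Let $f_1,\dots,f_r$ be polynomials of degree at most $d$, where $d\ge1$. Let $\Phi$ be a polynomial whose restriction to $V$ is integral over $(f_1,\dots,f_r)^\mu$. Then $\Phi=\sum h_jf_j$ on $V$, for polynomials $h_j$ with
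\[
\deg(h_jf_j)\le\max\big\{\deg\Phi+\mu\delta d^n,\ (n+1)d+b\big\}.
\]
\end{corollary}

\begin{proof}
Let $X\subseteq\bP^e$ be the closure of $V$, and take $\mu$ and $H$ from Theorem D(b). Choose $b$ so that $\O_X(b)-H$ is nef and every section of $\O_X(j)$ with $j\ge b$ extends to $\bP^e$. We may assume that some $f_j$ is nonzero on $V$.

Let $l$ be the displayed maximum. Homogenize the $f_j$ to sections $s_j$ of $L=\O_X(d)$, and $\Phi$ to a section $s$ of $N=\O_X(l)$. If $Z_i$ meets $V$, then $\ord_{E_i}(s)\ge\mu r_i$ by hypothesis. If $Z_i$ lies at infinity, then \eqref{eq.bezout} gives
\[
\ord_{E_i}(s)\ge l-\deg\Phi\ge\mu(L^n)\ge\mu r_i .
\]
Theorem D(b) therefore applies. The coefficients are sections of $\O_X(l-d)$ with $l-d\ge b$, so they come from forms of degree $l-d$. Dehomogenize.
\end{proof}

\section{Necessity of the hypotheses}

The cohomological hypothesis of Theorem A reflects a real obstruction. Each group $H^j(X,M)$ with $j>0$ occurs as the exact failure of division.

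\begin{proposition}\label{prop.necessary}
Let $X$ be a smooth projective variety of dimension $n$ in characteristic $p$, let $M$ be a line bundle, and let $2\le r\le n+1$. For $L$ sufficiently ample and general $s_1,\dots,s_r\in H^0(X,L)$,
\[
\frac{H^0\big(X,(M+rL)\otimes\tau(X,\ba^r)\big)}{\sum_js_j\,H^0\big(X,M+(r-1)L\big)}\cong H^{r-1}(X,M).
\]
\end{proposition}

\begin{proof}
Choose $L$ very ample with $H^q(X,M+jL)=0$ for all $q,j\ge1$. The zero scheme of the $s_j$ is smooth of codimension $r$, or empty. Hence $\tau(X,\ba^r)=\ba$, and the Koszul complex resolves $\ba(M+rL)$. The term of this resolution in degree $-j$ is a sum of copies of $M+(r-1-j)L$. Only its last term, a single copy of $M$ in degree $1-r$, can have higher cohomology. The hypercohomology spectral sequence now identifies the quotient with $H^{r-1}(X,M)$.
\end{proof}

Raynaud's surfaces \cite{Ra} carry an ample $A$ with $H^1(X,K_X+A)\ne0$. Taking $M=K_X+A$ and $r=2$, we see that the division theorem of \cite{EL} becomes false in characteristic $p$ if one simply replaces multiplier ideals by test ideals.

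\begin{remark}\label{rem.shift}
One cannot take $c=0$ in Theorem B for $X=\bP^3$ and $\sF=\O_X$. Otherwise the case $k=1$ would bound the regularity of an ideal generated by forms of degree $d$ by a linear function of $d$. But $(x^d,\,y^d,\,xz^{d-1}-yw^{d-1})$ has regularity $d^2-1$ \cite{Ca}.
\end{remark}

Nadel vanishing in characteristic zero does not require $L$ to be nef. This suggests the following problem, which we leave open.

\begin{question}
In Theorem C, can the nefness of $L$ be dropped if one assumes instead that $N-H-(t+c)L$ is nef?
\end{question}

\end{document}
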